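\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\SO}{\mathsf{SO}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\tL}{\mathtt{L}}
\newcommand{\tD}{\mathtt{D}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Margulis spacetimes of large cohomological dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that subgroups of $\SO^0(n+1,n)\ltimes\bR^{2n+1}$ which act properly on $\bR^{2n+1}$ and have Zariski dense linear part can have arbitrarily large cohomological dimension. More precisely, every cocompact arithmetic lattice of simplest type in $\SO^0(m,1)$ has a finite index subgroup $\Gamma$ such that $\Gamma*\bZ$ admits such an action for infinitely many $n$. We also obtain finitely generated examples whose quotient manifolds are not tame.
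\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

In this article, we use deformations of closed hyperbolic manifolds to construct Margulis spacetimes of signature $(n+1,n)$.

The Auslander conjecture predicts that a group acting properly and cocompactly by affine transformations is virtually solvable. Milnor \cite{Milnor} asked whether properness alone suffices, and Margulis \cite{Margulis} found counterexamples: free subgroups of $\SO(2,1)\ltimes\bR^3$. Abels--Margulis--Soifer \cite{AMS} extended this to higher dimensions. They proved that $\SO(n+1,n)\ltimes\bR^{2n+1}$ contains a properly acting subgroup with Zariski dense linear part exactly when $n$ is odd. We call the quotient manifolds of such groups \emph{Margulis spacetimes}.

How large can these groups be? A cocompact one would have virtual cohomological dimension $2n+1$, and Abels--Margulis--Soifer \cite{AMS7} single out this possibility for $n=3$ as an essential case of the Auslander conjecture. At the other extreme, all examples that we know of in the literature are virtually free (see \cite{AMS,Smilga} and the survey \cite{DDGS}). The natural candidates of dimension two, surface groups with Hitchin linear part, were ruled out by Danciger--Zhang \cite{DZ} and Labourie \cite{Labourie}.

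More is known for other linear parts. Danciger--Gu\'eritaud--Kassel \cite{DGK} showed that every right-angled Coxeter group acts properly on a Lie algebra $\so(p,q)$, using infinitesimal deformations which contract distances uniformly. From compact right-angled polytopes in $\bH^m$ they also obtained such deformations in real hyperbolic space. These polytopes exist only for $m\leq4$. In all of their examples the linear part lies in an adjoint representation.

We show that Zariski density in $\SO(n+1,n)$ imposes no bound on the cohomological dimension that is independent of $n$.

\begin{theorem}\label{thm:main}
Let $m\geq2$. Every cocompact arithmetic lattice of simplest type in $\SO^0(m,1)$ has a torsion-free subgroup $\Gamma$ of finite index with the following property. For every sufficiently large $Q$ and $n=2^{Q-1}-1$, there is an injective homomorphism
\[ \rho:\Gamma*\bZ\to\SO^0(n+1,n)\ltimes\bR^{2n+1} \]
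whose image acts properly on $\bR^{2n+1}$ and has Zariski dense linear part.
\end{theorem}

The resulting Margulis spacetime is homotopy equivalent to the wedge of a closed hyperbolic $m$-manifold and a circle. Passing to subgroups gives finitely generated examples which are not tame, in contrast with the three-dimensional results of Choi--Goldman \cite{CG} and Danciger--Gu\'eritaud--Kassel \cite{DGKlor}. Along the way we extend the real hyperbolic deformations of \cite{DGK} to every dimension $m$ (Theorem \ref{thm:bending}).

Theorem \ref{thm:main} does not decide the cocompact problem of \cite{AMS7}, since our $n$ is far larger than $m$. Also, our groups are free products, and their linear parts are not Anosov with respect to the stabilizer of a maximal isotropic plane. We do not know whether $\Gamma$ alone can have Zariski dense linear part when $m\geq3$.

\section*{Organization of the paper}
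Section 1 introduces expanding cocycles for convex cocompact groups.\\
Section 2 constructs a coloured system of walls for an arithmetic lattice.\\
In Section 3, we bend along all walls at once and obtain an expanding cocycle (Theorem \ref{thm:bending}).\\
In Section 4, we describe a representation of $\SO^0(Q,1)$ in $\SO^0(n+1,n)$ which turns derivatives of lengths into translations along a neutral line (Proposition \ref{prop:pairing}).\\
In Section 5, we add a generator and prove properness (Theorem \ref{thm:combination}). The main results are deduced in Section 6.\\
The appendix contains a uniform estimate for the bending and a lemma on Zariski density.

\section{Expanding cocycles}

In this section, we fix notation and define the deformations that we need.

Let $W$ be a real vector space with a form $\ip{\cdot}{\cdot}$ of signature $(Q,1)$, and let $o$ be a point of its hyperbolic space, so that $\ip{o}{o}=-1$. Reversing the sign of the form on $\bR o$ gives a Euclidean norm on $W$, hence on all spaces built from $W$. All norms below are of this kind. We identify $\Lambda^2W$ with $\so(W)$ by
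\[ (x\wedge y)(z)=\ip{y}{z}x-\ip{x}{z}y. \]

Let $\Gamma$ be a finitely generated group with word length $|\cdot|$. A homomorphism $j:\Gamma\to\SO^0(W)$ is \emph{convex cocompact} if $\gamma\mapsto j(\gamma)o$ is a quasi-isometric embedding. A \emph{cocycle} is a map $u:\Gamma\to\so(W)$ with $u(\gamma\delta)=u(\gamma)+\mathrm{Ad}(j(\gamma))u(\delta)$. We put
\[ C(\gamma)=-\ip{o}{j(\gamma)o}=\cosh d(o,j(\gamma)o),\qquad \dot C(\gamma)=-\ip{o}{u(\gamma)j(\gamma)o}. \]

\begin{definition}
The pair $(j,u)$ is \emph{expanding} if $j$ is convex cocompact and there are $c,K>0$ such that $\dot C(\gamma)/C(\gamma)\geq c|\gamma|-K$ for all $\gamma\in\Gamma$.
\end{definition}

\begin{remark}
Up to sign, this is the uniform contraction used in \cite{DGKlor,DGK}. It implies that the affine action $X\mapsto\mathrm{Ad}(j(\gamma))X+u(\gamma)$ on $\so(W)$ is proper. Indeed, if $\gamma$ sends $X$ to $Y$, then $u(\gamma)j(\gamma)=Yj(\gamma)-j(\gamma)X$, so $\dot C(\gamma)/C(\gamma)=O(\|X\|+\|Y\|)$.
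\end{remark}

\section{Walls in arithmetic manifolds}

In this section, we choose a system of hyperplanes and colour it. The arguments are of the kind used by Millson \cite{Millson} and Bergeron--Haglund--Wise \cite{BHW}.

Let $k\subset\bR$ be a totally real number field with ring of integers $\mathcal O$, and let $L=\mathcal O^{m+1}$. Consider a symmetric form $L\times L\to\mathcal O$ which has signature $(m,1)$ and becomes positive definite under every other embedding of $k$. The stabilizer $\Gamma_1$ of $L$ in $\SO^0(m,1)$ is a lattice, and lattices commensurable with it are said to be of \emph{simplest type}. We assume that $\Gamma_1$ is cocompact, which is automatic if $k\neq\mathbb Q$. The \emph{wall} of a spacelike vector $\nu$ is the hyperplane $\nu^\perp\cap\bH^m$.

\begin{lemma}\label{lem:walls}
There is a finite union $\cN$ of $\Gamma_1$-orbits of spacelike vectors of $L$ with the following properties.
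\begin{enumerate}[(i)]
\item Every open geodesic segment of length one crosses the wall of some $\nu\in\cN$ at an angle greater than $\pi/4$.
\item The number of $\nu\in\cN$ whose wall meets a ball of radius $2$ is uniformly bounded.
\end{enumerate}
\end{lemma}
\begin{proof}
The lines spanned by vectors of $L$ are dense in projective space. So for each unit segment, some $\nu\in L$ satisfies the condition in (i), and the same $\nu$ works for all nearby segments. Since $\Gamma_1$ acts cocompactly on the space of unit segments, finitely many orbits suffice.

The numbers $\ip{\nu}{\nu}$ for $\nu\in\cN$ form a finite set. Hence the $\nu$ whose walls meet a given compact set are bounded under every embedding of $k$, and there are finitely many of them. Cocompactness gives (ii).
\end{proof}

We say that $\nu,\nu'\in\cN$ \emph{meet} if their walls have a common point. For an integer $N$, the \emph{colour} of $\nu$ is its class in $L/NL$.

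\begin{lemma}\label{lem:colours}
Let $N$ be sufficiently large. If $\nu,\nu'\in\cN$ meet, then $\ip{\nu}{\nu'}$ depends only on their colours. If they also have the same colour, then $\nu=\nu'$.
\end{lemma}
\begin{proof}
Vectors which meet span a positive definite subspace. By the Cauchy--Schwarz inequality, all Galois conjugates of $\ip{\nu}{\nu'}$ are then uniformly bounded. So these products lie in a finite subset of $\mathcal O$, which includes the numbers $\ip{\nu}{\nu}$. Take $N$ so large that distinct elements of this set are distinct modulo $N$. The first claim follows. If $\nu\equiv\nu'$, we get $\ip{\nu}{\nu}=\ip{\nu}{\nu'}=\ip{\nu'}{\nu'}$, and thus $\nu=\nu'$.
\end{proof}

Fix such an $N\geq3$, and let $I$ be the finite set of colours. Let $\Gamma$ be any finite index subgroup of $\Gamma_1$ acting trivially on $L/NL$. It is torsion-free and preserves colours. Every lattice commensurable with $\Gamma_1$ contains such a subgroup.

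\section{Bending along crossing walls}

In this section, we construct an expanding pair for $\Gamma$. We use the bending deformation of Johnson--Millson \cite{JM}. Bendings along walls which cross do not commute in general. We make them commute by adding Euclidean coordinates in which the normal vectors become orthogonal. Extra coordinates indexed by colours are also used in \cite{DGK}, for polytopes which are already right-angled.

For distinct $i,i'\in I$, let $g_{ii'}$ be the value of $\ip{\nu}{\nu'}$ on vectors of these colours which meet. Let $g_{ii'}=0$ if there are no such vectors. A symmetric matrix with large diagonal is positive definite, so there are vectors $f_i$ in the Euclidean space $\bR^I$ with $\ip{f_i}{f_{i'}}=-g_{ii'}$ for $i\neq i'$. Let $(e_i)$ be an orthonormal basis of a second copy of $\bR^I$, and put
\[ W=\bR^{m,1}\oplus\bR^I\oplus\bR^I. \]
The group $\Gamma$ acts trivially on the last two summands. For $\nu\in\cN$ of colour $i$, define
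\[ \beta_\nu=(\nu+f_i)\wedge e_i\in\so(W). \]
Then $\gamma\beta_\nu\gamma^{-1}=\beta_{\gamma\nu}$ for $\gamma\in\Gamma$. If distinct vectors $\nu,\nu'$ meet, they have different colours $i,i'$, and the planes $\mathrm{span}(\nu+f_i,e_i)$ and $\mathrm{span}(\nu'+f_{i'},e_{i'})$ are orthogonal. Hence $\beta_\nu$ and $\beta_{\nu'}$ commute.

\begin{lemma}
There are elements $R_t(x,y)\in\SO^0(W)$, for $t\in\bR$ and $x,y\in\bH^m$, such that
\[ R_t(x,z)=R_t(x,y)R_t(y,z),\qquad R_t(\gamma x,\gamma y)=\gamma R_t(x,y)\gamma^{-1}. \]
If $x$ and $y$ lie on no wall, and $\nu_1,\dots,\nu_p\in\cN$ are the vectors whose walls separate them, in order of crossing from $x$ to $y$, then
\begin{equation}\label{eq:transport}
R_t(x,y)=e^{t\beta_1}\cdots e^{t\beta_p},\qquad \beta_l=\mathrm{sign}\ip{\nu_l}{y}\,\beta_{\nu_l}.
\end{equation}
\end{lemma}
\begin{proof}
Every point is the centre of a ball such that all walls meeting the ball pass through that point. For $x,y$ in such a ball, put
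\[ R_t(x,y)=\exp\Big(\frac t2\sum_{\nu\in\cN}\big(\mathrm{sign}\ip{\nu}{y}-\mathrm{sign}\ip{\nu}{x}\big)\beta_\nu\Big). \]
The nonzero terms commute, so the first identity holds within the ball. The formula does not depend on the ball. It therefore defines a parallel transport along paths which is invariant under homotopy. Since $\bH^m$ is simply connected, this transport depends only on the endpoints. It is equivariant, and along a geodesic it is given by \eqref{eq:transport}.
\end{proof}

Choose $o\in\bH^m$ on no wall. By the lemma, $j_t(\gamma)=R_t(o,\gamma o)\gamma$ defines a homomorphism $j_t:\Gamma\to\SO^0(W)$. Its derivative gives a cocycle $u_t=-(\partial_tj_t)j_t^{-1}$.

\begin{theorem}\label{thm:bending}
For all sufficiently small $t>0$, the pair $(j_t,u_t)$ is expanding.
\end{theorem}
\begin{proof}
Let $y=\gamma o$ and $d=d(o,y)$, which is comparable to $|\gamma|$. We may discard the finitely many $\gamma$ with $d<1$. Consider the entire function
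\[ C_\gamma(t)=-\ip{o}{R_t(o,y)y}. \]
By Lemma \ref{lem:analytic}, there are $t_0,K_0>0$, independent of $\gamma$, such that $h=\log C_\gamma$ is holomorphic for $|t|\leq t_0$ and
\begin{equation}\label{eq:hbound}
|h(t)-d|\leq K_0|t|d+2.
\end{equation}
In particular, $j_t$ is convex cocompact for small real $t$.

The isometry which negates all $e_i$ and fixes the other summands sends each $\beta_\nu$ to $-\beta_\nu$. Hence $h$ is even, and Cauchy's estimates give
\begin{equation}\label{eq:cauchy}
|h'(t)-th''(0)|\leq K_1t^3d\qquad\text{for }0<t\leq t_0/2,
\end{equation}
with $K_1$ independent of $\gamma$.

Next we estimate $h''(0)=C_\gamma''(0)/\cosh d$. In the notation of \eqref{eq:transport},
\[ C_\gamma''(0)=-\sum_l\ip{o}{\beta_l^2y}-2\sum_{l<l'}\ip{o}{\beta_l\beta_{l'}y}. \]
If $\nu_{l'}$ has colour $i$, then $\beta_{l'}y=-|\ip{\nu_{l'}}{y}|e_i$. So $\ip{o}{\beta_l\beta_{l'}y}$ vanishes when $\nu_l$ and $\nu_{l'}$ have different colours. When the colours agree it equals $|\ip{\nu_l}{o}\ip{\nu_{l'}}{y}|$, because $\ip{\nu_l}{o}$ and $\ip{\nu_l}{y}$ have opposite signs. Suppose that the $l$-th wall is crossed at distance $s_l$ from $o$ and at angle $\theta_l$. Dropping the terms with $l<l'$ gives
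\[ C_\gamma''(0)\leq-\sum_l\ip{\nu_l}{\nu_l}\sin^2\theta_l\,\sinh(s_l)\sinh(d-s_l). \]
By Lemma \ref{lem:walls}, at least $d-3$ crossings have $\theta_l>\pi/4$ and $1\leq s_l\leq d-1$. For these, $\sinh(s_l)\sinh(d-s_l)\geq\frac16\cosh d$. Thus $h''(0)\leq-c_1(d-3)$ for a constant $c_1>0$.

For the pair $(j_t,u_t)$ we have $\dot C(\gamma)/C(\gamma)=-h'(t)$. If $K_1t^2\leq c_1/2$, then \eqref{eq:cauchy} shows that this is at least $c_1t(d/2-3)$.
\end{proof}

\section{Isotropic planes in the even exterior algebra}

In this section, $W$ has signature $(Q,1)$ with $Q\geq3$, and $G=\SO^0(W)$. We attach a maximal isotropic plane to each null direction of $W$ and compute how two such planes pair.

The form induced on $\Lambda^{\mathrm{even}}W$ has signature $(2^{Q-1},2^{Q-1})$. Put
\[ V=1^\perp=\Lambda^2W\oplus\Lambda^4W\oplus\cdots,\qquad n=2^{Q-1}-1,\qquad r=2^{Q-2}. \]
Then $V$ has signature $(n,n+1)$, so $\SO^0(V)\cong\SO^0(n+1,n)$. The group $G$ acts on $V$, and $V$ contains $\so(W)$ as a subrepresentation.

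For $v\in W$, let $\mathsf c(v)$ be the sum of the exterior product with $v$ and the contraction with $v$. These operators on $\Lambda W$ are self-adjoint and satisfy
\begin{equation}\label{eq:clifford}
\mathsf c(v)\mathsf c(w)+\mathsf c(w)\mathsf c(v)=2\ip{v}{w}.
\end{equation}
For future null vectors $v,w$ which are not proportional, define
\[ \widehat E_v=\mathsf c(v)\Lambda^{\mathrm{odd}}W,\qquad E_v=\widehat E_v\cap V,\qquad \zeta(v,w)=\frac{v\wedge w}{\ip{v}{w}}. \]
Note that $\zeta(w,v)=-\zeta(v,w)$ and $\ip{\zeta(v,w)}{\zeta(v,w)}=-1$.

\begin{lemma}\label{lem:splitting}
The planes $E_v$ and $E_w$ are isotropic of dimension $n$ and orthogonal to $\zeta=\zeta(v,w)$. Moreover, $V=E_v\oplus\bR\zeta\oplus E_w$.
\end{lemma}
\begin{proof}
By \eqref{eq:clifford}, the spaces $\widehat E_v$ and $\widehat E_w$ are isotropic and span $\Lambda^{\mathrm{even}}W$. So they are complementary and have dimension $n+1$. We have
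\[ 1+\zeta=\frac{\mathsf c(v)w}{\ip{v}{w}}\in\widehat E_v,\qquad 1-\zeta=\frac{\mathsf c(w)v}{\ip{v}{w}}\in\widehat E_w. \]
Hence $\widehat E_v=E_v\oplus\bR(1+\zeta)$ and $\widehat E_w=E_w\oplus\bR(1-\zeta)$, which gives the splitting. A vector of $E_v$ is orthogonal to $1$ and to $1+\zeta$, hence to $\zeta$. The same holds for $E_w$.
\end{proof}

Let $\sS=\Lambda^nV$, with its induced nondegenerate symmetric form $B$. For $g\in\SO(V)$, write $\tL(g)$ for its action on $\sS$. The stabilizer in $G$ of a null vector $v$ is $\SO(Q-1)\ltimes\bR^{Q-1}$. It has no nontrivial continuous real character, so it fixes the line $\Lambda^nE_v$ pointwise. We can therefore choose a $G$-equivariant map $\Phi$ on the future null cone with $0\neq\Phi(v)\in\Lambda^nE_v$.

\begin{proposition}\label{prop:pairing}
There are a constant $\kappa\neq0$ and an $\SO(V)$-equivariant linear map $A:V\to\mathrm{End}(\sS)$ such that the following hold for all $g\in G$, all $z\in V$ and all $v,w$ as above.
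\begin{enumerate}[(i)]
\item $\|\tL(g)\|=e^{r\,d(o,go)}$.
\item $B(\Phi(v),\Phi(w))=\kappa\,|\ip{v}{w}|^r$.
\item $B(A(z)\Phi(v),\Phi(w))=-\ip{z}{\zeta(v,w)}\,B(\Phi(v),\Phi(w))$.
\end{enumerate}
For $z\in\so(W)$, we have $-\ip{z}{\zeta(v,w)}=\ip{zv}{w}/\ip{v}{w}$.
\end{proposition}
\begin{proof}
Let $a_s\in G$ multiply $v$ by $e^s$, multiply $w$ by $e^{-s}$ and fix $U=\{v,w\}^\perp$. Its eigenvalues on $V$ are $e^s$, $1$ and $e^{-s}$, with multiplicities $r$, $n$ and $r$. Since $r\leq n$, the product of the $n$ largest is $e^{r|s|}$. The Cartan decomposition of $G$ gives (i).

The $e^s$-eigenspace is $V^+=v\wedge\Lambda^{\mathrm{odd}}U$, which lies in $E_v$. Since $E_v$ is isotropic, it lies in $(V^+)^\perp$, the sum of $V^+$ and the fixed space. So $a_s$ has determinant $e^{rs}$ on $E_v$, and $\Phi$ is homogeneous of degree $r$. The group $G$ is transitive on pairs $(v,w)$ with a given value of $\ip{v}{w}$. This proves (ii), and $\kappa\neq0$ by Lemma \ref{lem:splitting}.

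Identify $\Lambda^{2n+1}V$ with $\bR$. The linear form $z\mapsto z\wedge\Phi(v)\wedge\Phi(w)$ is nonzero and vanishes on $E_v\oplus E_w$, so it is a multiple of $\ip{z}{\zeta(v,w)}$. By homogeneity and transitivity, it equals $\kappa'|\ip{v}{w}|^r\ip{z}{\zeta(v,w)}$ for a constant $\kappa'\neq0$. Now (iii) holds if we define $A$ by
\[ B(A(z)X,Y)=-\frac{\kappa}{\kappa'}\,z\wedge X\wedge Y. \]
The last assertion is the identity $\ip{z}{v\wedge w}=-\ip{zv}{w}$, which is immediate for decomposable $z$.
\end{proof}

\section{Adding a generator}

In this section, we turn an expanding pair into a proper action with Zariski dense linear part. The argument is a ping-pong in the spirit of \cite{Margulis,AMS}. We keep track of translations by treating them as derivatives, a point of view due to Goldman--Margulis \cite{GM} and developed for $\SO(n+1,n)$ in \cite{DZ,Ghosh}.

\begin{theorem}\label{thm:combination}
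Let $\Gamma$ be a torsion-free group with an expanding pair $(j,u)$ in $\SO^0(Q_0,1)$, where $Q_0\geq2$. Let $\gamma_*\in\Gamma$ be nontrivial, $Q>Q_0$ and $n=2^{Q-1}-1$. Then there is an injective homomorphism
\[ \rho:\Gamma*\langle\tau\rangle\to\SO^0(n+1,n)\ltimes\bR^{2n+1} \]
whose image acts properly, and such that the linear part of $\rho(\langle\gamma_*,\tau\rangle)$ is Zariski dense.
\end{theorem}

Let $W=\bR^{Q_0,1}\oplus\bR^{Q-Q_0}$, with $o$ in the first summand, and use the notation of Section 4. An element $\gamma\in\Gamma$ acts on $V$ with linear part induced by $j(\gamma)$ and translation part $u(\gamma)\in\Lambda^2W\subset V$. This defines $\rho$ on $\Gamma$.

For any $g\in\SO(V)\ltimes V$ with translation part $u_g$, let $\tL(g)$ be the action of its linear part on $\sS$, and put $\tD(g)=A(u_g)\tL(g)$. The equivariance of $A$ gives
\[ \tD(gh)=\tD(g)\tL(h)+\tL(g)\tD(h). \]
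So $g\mapsto\hat g=\tL(g)+\varepsilon\tD(g)$ is a representation over $\bR[\varepsilon]/(\varepsilon^2)$. Equivariance also gives
\begin{equation}\label{eq:displacement}
gx=y\quad\Longrightarrow\quad\tD(g)=A(y)\tL(g)-\tL(g)A(x).
\end{equation}

Choose a unit vector $e\in\bR^{Q-Q_0}$. For $a=\pm1$, put $v_a=o+ae$ and $\Phi_a=\Phi(v_a)$. We call a triple $(\gamma,a,b)\in\Gamma\times\{\pm1\}^2$ \emph{admissible} if $\gamma\neq1$ or $a\neq b$.

\begin{lemma}\label{lem:open}
There are $\eta,c,K>0$ such that $\|\tD(\gamma)\|\leq K|\gamma|\,\|\tL(\gamma)\|$ for all $\gamma\in\Gamma$, and
\[ |B(\tL(\gamma)X,Y)|\geq c\|\tL(\gamma)\|,\qquad\frac{B(\tD(\gamma)X,Y)}{B(\tL(\gamma)X,Y)}\geq c|\gamma|-K \]
whenever $(\gamma,a,b)$ is admissible, $\|X-\Phi_a\|\leq\eta$ and $\|Y-\Phi_b\|\leq\eta$.
\end{lemma}
\begin{proof}
Write $\gamma=s_1\cdots s_p$ as a shortest word, and let $\gamma_l=s_1\cdots s_l$. Then
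\[ \tD(\gamma)=\sum_{l=1}^p\tL(\gamma_{l-1})A(u(s_l))\tL(\gamma_{l-1}^{-1}\gamma). \]
By the Morse lemma, the points $j(\gamma_l)o$ lie uniformly close to the segment from $o$ to $j(\gamma)o$. By Proposition \ref{prop:pairing}(i), each term is therefore $O(\|\tL(\gamma)\|)$. This proves the first bound.

Next, we have
\[ \ip{j(\gamma)v_a}{v_b}=-(C(\gamma)-ab),\qquad\ip{u(\gamma)j(\gamma)v_a}{v_b}=-\dot C(\gamma). \]
Since $\Gamma$ is torsion-free and $j$ is convex cocompact, $C(\gamma)-1$ is bounded away from zero for $\gamma\neq1$. So $C(\gamma)-ab$ is comparable to $C(\gamma)$ on admissible triples. Proposition \ref{prop:pairing} gives
\[ B(\tL(\gamma)\Phi_a,\Phi_b)=\kappa(C(\gamma)-ab)^r,\qquad\frac{B(\tD(\gamma)\Phi_a,\Phi_b)}{B(\tL(\gamma)\Phi_a,\Phi_b)}=\frac{\dot C(\gamma)}{C(\gamma)-ab}. \]
As $(j,u)$ is expanding, both inequalities hold for $X=\Phi_a$ and $Y=\Phi_b$. Moving $X$ and $Y$ by at most $\eta$ changes the first quantity by $O(\eta\|\tL(\gamma)\|)$. By the bound on $\tD(\gamma)$, it changes the quotient by $O(\eta|\gamma|)$. Taking $\eta$ small and adjusting $c$ finishes the proof.
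\end{proof}

We now choose the new generator. Let $\zeta=\zeta(v_1,v_{-1})$. Let $T_0\in\SO^0(V)$ preserve the splitting $E_{v_1}\oplus\bR\zeta\oplus E_{v_{-1}}$, fix $\zeta$, and be diagonalizable on $E_{v_1}$ with multiplicatively independent eigenvalues greater than $1$. Every nontrivial power of $T_0$ generates a Zariski dense subgroup of the same maximal torus. By Lemma \ref{lem:dense}, we can choose $g\in\SO^0(V)$ such that
\begin{itemize}
\item the vectors $\Psi_a=\tL(g)\Phi_a$ satisfy $\|\Psi_a-\Phi_a\|\leq\eta/2$,
\item for every $k\geq1$, the element $T=gT_0^kg^{-1}$ and the linear part of $\gamma_*$ generate a Zariski dense subgroup.
\end{itemize}
Put $z=g\zeta$ and $\sigma=2K+2$. We let $\tau$ act by
\[ x\mapsto Tx+\sigma z, \]
where $k$ will be taken large.

For $a=\pm1$, the largest eigenvalue $\lambda$ of $\tL(T^a)$ is simple and does not depend on $a$. Its eigenvector is $\Psi_a$. Thus $\tL(T^a)=\lambda(\Pi_a+R_a)$, where
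\[ \Pi_aX=\frac{B(X,\Psi_{-a})}{B_0}\Psi_a,\qquad B_0=B(\Psi_1,\Psi_{-1}), \]
and $\theta=\max_a\|R_a\|$ tends to zero as $k\to\infty$. The operator $A(z)$ commutes with $\tL(T)$, so $\Psi_a$ is one of its eigenvectors. Proposition \ref{prop:pairing}(iii) shows that $A(z)\Psi_a=a\Psi_a$. Therefore
\begin{equation}\label{eq:tau}
\hat\tau^a=\lambda(1+\varepsilon\sigma)(\Pi_a+\hat R_a),\qquad\hat R_a=R_a+\varepsilon\sigma(aA(z)-1)R_a.
\end{equation}
In particular, $\tau$ and $\tau^{-1}$ contribute the same factor $1+\varepsilon\sigma$.

Every element of $\Gamma*\langle\tau\rangle$ can be written as
\[ w=\gamma_0\tau^{a_1}\gamma_1\cdots\tau^{a_p}\gamma_p,\qquad a_l=\pm1, \]
where $\gamma_l\neq1$ whenever $0<l<p$ and $a_l\neq a_{l+1}$. Put $a_0=a_1$ and $a_{p+1}=a_p$. If $p=0$, let $a_0=a_1$ be either sign. Then $(\gamma_l,a_{l+1},-a_l)$ is admissible for $0\leq l\leq p$.

\begin{proposition}\label{prop:words}
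Let $k$ be sufficiently large. There is $K_2>0$ such that for every $w$ as above, with $X=\Psi_{a_{p+1}}$ and $Y=\Psi_{-a_0}$, we have
\[ \|\tL(w)X\|\leq K_2|B(\tL(w)X,Y)|,\qquad\frac{B(\tD(w)X,Y)}{B(\tL(w)X,Y)}\geq p+\frac c2\sum_{l=0}^p|\gamma_l|-K. \]
\end{proposition}
\begin{proof}
For $\mu=\mu^0+\varepsilon\mu^1$ with $\mu^0\neq0$, write $\delta(\mu)=\mu^1/\mu^0$. This turns products into sums. Starting from $\hat X_{p+1}=X$, define by descending induction
\[ \mu_l=B(\hat\gamma_l\hat X_{l+1},\Psi_{-a_l}),\qquad\hat X_l=\Psi_{a_l}+\frac{B_0}{\mu_l}\hat R_{a_l}\hat\gamma_l\hat X_{l+1}, \]
the first for $l\geq0$ and the second for $l\geq1$. Write $\hat X_l=X_l+\varepsilon X_l'$.

Suppose that $\|X_{l+1}-\Psi_{a_{l+1}}\|\leq\eta/2$. Lemma \ref{lem:open} gives $|\mu_l^0|\geq c\|\tL(\gamma_l)\|$, so $\hat X_l$ is defined. The same lemma gives a constant $K_1\geq1$, independent of $w$ and $k$, such that
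\begin{align*}
\delta(\mu_l)&\geq c|\gamma_l|-K-K_1\|X'_{l+1}\|,&|\delta(\mu_l)|&\leq K_1(|\gamma_l|+\|X'_{l+1}\|),\\
\|X_l-\Psi_{a_l}\|&\leq K_1\theta,&\|X_l'\|&\leq K_1\theta(\sigma+|\gamma_l|+\|X'_{l+1}\|).
\end{align*}
Take $k$ so large that $K_1\theta\leq\eta/2$ and $4K_1^2\theta\leq\min(c,1)$. Then the induction continues. Summing the last inequality over $l$ and using $X'_{p+1}=0$, we get
\begin{equation}\label{eq:errors}
K_1\sum_{l=1}^p\|X'_l\|\leq2K_1^2\theta\Big(p\sigma+\sum_{l=0}^p|\gamma_l|\Big)\leq\frac{p\sigma}2+\frac c2\sum_{l=0}^p|\gamma_l|.
\end{equation}

By \eqref{eq:tau},
\[ \hat wX=\Big(\frac{\lambda(1+\varepsilon\sigma)}{B_0}\Big)^p\mu_1\cdots\mu_p\;\hat\gamma_0\hat X_1. \]
Pairing with $Y$ replaces $\hat\gamma_0\hat X_1$ by $\mu_0$. Since $|\mu_0^0|\geq c\|\tL(\gamma_0)\|$ and $X_1$ is bounded, the first inequality follows. The quotient in the second is
\[ \delta\big(B(\hat wX,Y)\big)=p\sigma+\sum_{l=0}^p\delta(\mu_l). \]
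By the lower bound for $\delta(\mu_l)$ and \eqref{eq:errors}, this is at least $p\sigma/2+\frac c2\sum_l|\gamma_l|-(p+1)K$. Since $\sigma=2K+2$, we are done.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:combination}]
Zariski density holds by the choice of $g$. Suppose that $\rho(w)x=y$, and let $X,Y$ be as in Proposition \ref{prop:words}. Passing from $w$ to $w^{-1}$ exchanges $X$ and $Y$. Hence both $\|\tL(w)X\|$ and $\|\tL(w^{-1})Y\|$ are at most $K_2|B(\tL(w)X,Y)|$. By \eqref{eq:displacement},
\[ B(\tD(w)X,Y)=B(A(y)\tL(w)X,Y)-B(A(x)X,\tL(w^{-1})Y). \]
Dividing by $B(\tL(w)X,Y)$, we find a constant $K_3$, independent of $w$, $x$ and $y$, with
\[ p+\frac c2\sum_{l=0}^p|\gamma_l|\leq K+K_3(\|x\|+\|y\|). \]
So only finitely many $w$ move a given compact set to meet itself, and the action is proper. The group $\Gamma*\langle\tau\rangle$ is torsion-free, so the action is also free and $\rho$ is injective.
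\end{proof}

\section{Margulis spacetimes of large dimension}

In this section, we put the two constructions together.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose $\Gamma$ inside the given lattice as in Section 2. By Theorem \ref{thm:bending}, it has an expanding pair in $\SO^0(m+2|I|,1)$. Theorem \ref{thm:combination} applies for every $Q>m+2|I|$.
\end{proof}

\begin{corollary}
For every $m\geq2$, there is a Margulis spacetime whose fundamental group is word hyperbolic of cohomological dimension $m$.
\end{corollary}
\begin{proof}
The form $x_1^2+\dots+x_m^2-\sqrt2\,x_0^2$ over $\mathbb Q(\sqrt2)$ gives a cocompact lattice of simplest type. The group $\Gamma*\bZ$ of Theorem \ref{thm:main} is word hyperbolic and has cohomological dimension $m$.
\end{proof}

\begin{corollary}
There is a Margulis spacetime whose fundamental group is finitely generated but not finitely presented. In particular, it is not homeomorphic to the interior of a compact manifold.
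\end{corollary}
\begin{proof}
Take $m=4$. Kapovich \cite{Kapovich} showed that every arithmetic lattice in $\mathsf O(4,1)$ has a finitely generated subgroup which is not finitely presented. Let $\Delta$ be such a subgroup of $\Gamma$, and apply Theorem \ref{thm:combination} to $\Gamma$ with $\gamma_*\in\Delta$. The subgroup $\Delta*\langle\tau\rangle$ acts properly and has Zariski dense linear part. It retracts onto $\Delta$, so it is not finitely presented.
\end{proof}

\section{Appendix}

\subsection{Uniform analyticity of the bending}

We use the notation of Section 3.

\begin{lemma}\label{lem:analytic}
There are $t_0,K_0>0$ with the following property. If $d=d(o,\gamma o)\geq1$, then $C_\gamma$ has a holomorphic logarithm on $|t|\leq t_0$ which is real at $0$ and satisfies \eqref{eq:hbound}.
\end{lemma}
\begin{proof}
Let $a_s$ be the translation along the geodesic from $o$ to $y=\gamma o$, acting trivially on $\{o,y\}^\perp$. Put $\tilde\beta_l=a_{-s_l}\beta_la_{s_l}$, where $s_l$ is the time of the $l$-th crossing. The vector $a_{-s_l}\nu_l$ is orthogonal to $o$, so the operators $\tilde\beta_l$ are uniformly bounded. We have
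\[ R_t(o,y)y=a_{s_1}e^{t\tilde\beta_1}a_{s_2-s_1}\cdots e^{t\tilde\beta_p}a_{d-s_p}\,o. \]
Cut $[0,d]$ into $q=\lfloor d\rfloor$ intervals of equal length $\ell\in[1,2)$. Each contains boundedly many crossings, by Lemma \ref{lem:walls}(ii). Hence $R_t(o,y)y=M_1(t)\cdots M_q(t)\,o$, where the $M_i$ are holomorphic and $M_i(t)=a_\ell+O(|t|)$ uniformly for $|t|\leq1$.

Write $o=(p_++p_-)/\sqrt2$, where $p_\pm$ are unit vectors with $a_sp_\pm=e^{\pm s}p_\pm$. Decompose $\xi\in W\otimes\mathbb C$ as $\xi=\alpha(\xi)p_++\xi'$, with $\xi'$ in the sum of the other eigenspaces of $a_s$. The map $a_\ell$ multiplies $\alpha(\xi)$ by $e^\ell$ and preserves the other summand, where it has norm one.

It follows that, for $|t|$ small, each $M_i(t)$ maps the cone $\{\|\xi'\|\leq|\alpha(\xi)|\}$ into the cone $\{\|\xi'\|\leq\frac12|\alpha(\xi)|\}$. In doing so it multiplies $\alpha$ by $e^\ell(1+O(|t|))$. The first cone contains $o$. Moreover, $-\ip{o}{\xi}$ is the sum of the $p_+$ and $p_-$ coordinates of $\xi$, divided by $\sqrt2$. Therefore
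\[ C_\gamma(t)=\frac{e^d}2\,(1+\chi_0(t))\prod_{i=1}^q(1+\chi_i(t)), \]
with holomorphic functions satisfying $|\chi_0|\leq\frac12$ and $\chi_i=O(|t|)$ for $i\geq1$. Taking the principal logarithm of each factor proves the lemma.
\end{proof}

\subsection{Zariski density}

\begin{lemma}\label{lem:dense}
Let $\mathsf T$ be a maximal torus of $\mathsf G=\SO(V\otimes\mathbb C)$, and let $h\in\mathsf G$ be nontrivial. There are elements $g\in\SO^0(V)$ arbitrarily close to the identity such that $h$ and $g\mathsf Tg^{-1}$ generate a Zariski dense subgroup of $\mathsf G$.
\end{lemma}
\begin{proof}
A Lie subalgebra containing the Lie algebra of $\mathsf T$ is the sum of that algebra and some root spaces. So there are only finitely many of them. If the conclusion fails for $g$, then $g^{-1}hg$ normalizes a proper subalgebra $\mathfrak h$ from this list.

For each $\mathfrak h$, this is a Zariski closed condition on $g$. It cannot hold for all $g\in\mathsf G$. Indeed, $\dim V$ is odd, so $\mathsf G$ is simple and is generated by the conjugates of $h$, and $\mathfrak h$ would be a nonzero proper ideal. Every neighbourhood of the identity in $\SO^0(V)$ is Zariski dense in $\mathsf G$, so it contains an element avoiding these finitely many proper closed subsets.
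\end{proof}

\end{document}
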